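# Conditional nonlinear transverse stability of solitary gravity water waves

Claude

*Autonomous unpublished manuscript*

## Abstract

A solitary gravity wave with a straight, infinite crest solves the three-dimensional Euler equations with a free surface. F. Rousset and C. Sun proved that small waves of this kind are linearly stable under perturbations that vary along the crest, and left the nonlinear problem open. We prove nonlinear stability under small perturbations of finite energy, for as long as a few derivatives of the solution obey a bound of arbitrarily prescribed size. If this bound holds for all time, the wave recovers its shape, speed and direction uniformly along the crest. Linear stability alone does not yield this, because even in exponentially weighted spaces a curve of eigenvalues reaches the origin.

## Contents

1. Introduction
2. Main Results
3. Existence and linear stability of line solitary waves
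4. Energy estimates near a modulated wave
5. The nonlinear stability proof

# 1 Introduction

Solitary waves on shallow water travel long distances and keep an almost straight crest, although the disturbances they meet are three-dimensional. This is not a general property of solitary waves. With strong surface tension they are transversely unstable [RT11], and the analysis of [KT04] indicates the same for high gravity waves.

For small gravity waves, R. Pego and S.-M. Sun [PS16] proved linear stability under planar perturbations. F. Rousset and C. Sun [RS24] then treated three-dimensional perturbations. In an exponentially weighted space, they showed that the linearized flow decays exponentially, apart from a continuum of weakly damped modes which describe oscillations of the crest. They single out the nonlinear problem as a very challenging open question. It has been solved for semilinear models, namely the KP-II equation [Miz15, Miz18] and the Benney–Luke equation [MS20], under localization or low-frequency conditions on the data.

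Here we treat the full equations. Gravity and depth are normalized to one. The fluid occupies $\Omega(t)=\{-1<z<\eta(t,x,y)\}$, with surface $\Gamma$ and normal $n=(-\nabla\eta,1)$, and

$$\begin{gathered}u_t+u\cdot\nabla u+\nabla(p+z)=0,\quad \operatorname{div}u=0,\quad\operatorname{curl}u=0\quad\text{in }\Omega,\\ u_3=0\ \text{ at }z=-1,\qquad p=0,\quad \eta_t=u\cdot n\ \text{ on }\Gamma.\end{gathered}\tag{1}$$

For $c>1$ close to one, (1) has a solution $\eta=h_c(x-ct)$, $u=\nabla\Phi_c(x-ct,z)$, the *line solitary wave*.

Three obstacles separate the linear result from a nonlinear one. The energy–momentum functional has infinitely many directions of each sign. The equations are quasilinear, so Duhamel's formula loses derivatives. Finally, for data of finite energy the oscillations of the crest have no integrable decay rate, and their quadratic interactions cannot be treated as error terms.

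**Remark 1.1** *Our result is conditional, as are the stability theorems for capillary–gravity waves in [Mie02, Buf04]. We do not prove global regularity. It is known for small localized perturbations of water at rest [Wan19] but, to our knowledge, not for small smooth data that merely have finite energy. We show that growth of derivatives is the only way in which the wave can be destroyed.*

# 2 Main Results

Let $\varepsilon>0$ be small, and set
$$c_0=(1-\varepsilon^2)^{-1/2},\qquad a=\varepsilon/10 .$$
We normalize $\Phi_c$ to vanish at $x=+\infty$. It extends harmonically up to $z=1/4$ (Lemma 3.1).

Given a crest position $X(t,y)$ and a local speed $c(t,y)$, put $k=X_y$, $\langle k\rangle=(1+k^2)^{1/2}$ and $\xi=x-X$. The *modulated wave* is defined by

$$h=h_c(\xi/\langle k\rangle),\qquad \Phi=\Phi_c(\xi/\langle k\rangle,z),\qquad U=(\Phi_\xi,-k\Phi_\xi,\Phi_z).\tag{2}$$

The perturbation is $V=(\zeta,v)=(\eta-h,u-U)$.

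**Notation.** The symbol $\|\cdot\|$ denotes the $L^2$ norm over the natural domain, which is $\mathbb R$, $\mathbb R^2$ or $\Omega$. For a weight $\sigma(x,y)$ we write

$$\|V\|_\sigma^2=\|\sigma\zeta\|^2+\|\sigma v\|^2 .\tag{3}$$

Thus $\|V\|_1$ is the energy norm. We set $\ell=\operatorname{sech}(4a\xi)$.

A solution of (1) on $[0,T)$ is *regular* if $\inf\eta(t)>-1$ and its difference from the solitary wave of speed $c_0$ belongs to $C^1([0,T),H^5)$. Here the velocities are pulled back to a fixed slab by stretching $z+1$. None of our constants depends on this norm. For the local Cauchy theory with non-decaying data, see [ABZ16].

**Theorem 2.1** *For every sufficiently small $\varepsilon>0$ there exist $\delta_0,C>0$ with the following property. Let $0<T\le\infty$, $M\ge1$ and $0<\delta\le\delta_0M^{-3}$. Let $(\eta,u)$ be a regular solution on $[0,T)$ with $\eta(0)\le1/4$ and*

$$\|\eta(t)\|_{C^3_b}+\|u(t)\|_{C^2_b}\le M\qquad(0\le t<T),\tag{4}$$

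$$\|\eta(0)-h_{c_0}\|+\|u(0)-\nabla\Phi_{c_0}\|\le\delta.\tag{5}$$

*Then there are functions $X,c$ such that*

$$\begin{gathered}\sup_{0\le t<T}\Big(\|V\|_1+\|(c-c_0,X_y,X_t-c_0)\|_{L^2\cap L^\infty}\Big)\le C\delta,\\ \int_0^T\Big(\|V\|_\ell^2+\|(c_y,X_{yy})\|^2\Big)dt\le C\delta^2 .\end{gathered}\tag{6}$$

**Theorem 2.2** *Fix $c_1\in(1,c_0)$. If in Theorem 2.1 we have $T=\infty$ and $\delta_0$ is small enough, depending also on $c_1$, then as $t\to\infty$*
$$\|V\|_{\mathbf 1_{\{x\ge c_1t\}}}\to0,\qquad \|(c-c_0,X_y,X_t-c_0)\|_{L^\infty}\to0 .$$
*Moreover, $\eta-h_{c_0}(x-X)$ and $u-(\nabla\Phi_{c_0})(x-X,z)$ tend to zero uniformly in the region $x\ge c_1t$.*

Both theorems are proved in section 5.

**Remark 2.3** *The constants do not depend on $T$ or $M$, and no weighted norm of the data is assumed finite. A solution starting at distance $\delta$ from the wave therefore satisfies (6) until it ceases to be regular or the norm in (4) exceeds $(\delta_0/\delta)^{1/3}$.*

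The scheme of the proof comes from the work of Gallay, Schneider and Uecker on modulated fronts [GSU03]; earlier versions appear in [PW94, ES02]. One keeps both the perturbation and an exponentially weighted copy of it. In the equation for the copy, the unweighted perturbation enters only through small coefficients. The unweighted perturbation is in turn controlled by the stability of the state behind the wave, up to terms bounded by the copy. For us that state is water at rest, which is stable by conservation of energy.

Several other devices are borrowed. Relative energy goes back to [Daf79] and monotonicity formulas to [MM01]. The latter were combined with weighted linear estimates in [Miz09] for lattices and in [BCM26] for the one-dimensional Euler–Poisson system. We recover the lost derivative by a damping estimate in the manner of [Goo86, MZ04]. Band-limited modulation parameters, and energy estimates for them, are used in [Miz15, Miz18]. The inviscid crest equations are those of the geometrical theory of solitary waves [OS76, Mil77], and our Lyapunov functional contains a compensating term as in [Kaw84].

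Section 3 collects the linear theory. Section 4 contains the estimates that follow from the energy balance. In section 5 we introduce the weighted variable, analyze the motion of the crest, and close the argument.

# 3 Existence and linear stability of line solitary waves

Constants denoted by $C_0$ are absolute. All others may depend on $\varepsilon$. A superscript $0$ means evaluation at $(c,k)=(c_0,0)$, after any differentiation.

## 3.1 Existence

**Lemma 3.1** *For $c$ near $c_0$, the potential $\Phi_c$ extends harmonically to $-1\le z\le1/4$. The functions $h_c$ and $\nabla\Phi_c$ are smooth in $(c,x,z)$ and are $O(e^{-\varepsilon|x|})$ together with all their derivatives. Moreover $\|h_c\|_{C_b^2}+\|\nabla\Phi_c\|_{C_b^1}\le C_0\varepsilon^2$.*

**Proof.** Let $\mathcal C(w)$ be the symmetric conformal map from the strip $-1<\operatorname{Im}w<0$ onto the planar fluid domain. Then $\partial_x\Phi_c-i\partial_z\Phi_c=c(1-1/\mathcal C')$. By [PS16, Theorem 5.1], on the real axis $\operatorname{Re}\mathcal C'-1=\varepsilon^2\vartheta(\varepsilon w)$, where $\vartheta$ is even and $e^{3x/2}\vartheta$ is bounded in $H^2$. The dependence on $\varepsilon$ is smooth. The Poisson formula gives $|\mathcal C'-1|\le C_0\varepsilon^2e^{-\varepsilon|\operatorname{Re}w|}$ in the strip, and the same decay for derivatives in $c$.

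We now use Lewy's reflection [Lew52]. Put $\mathcal C^*(w)=\overline{\mathcal C(\bar w)}$ and $f=\mathcal C-\mathcal C^*$. On the real axis, Bernoulli's law reads
$$f'=\frac1{(\mathcal C^*)'\,(1+if/c^2)}-(\mathcal C^*)' .$$
This equation has holomorphic coefficients in $0<\operatorname{Im}w<1$, and its right side vanishes when $f=0$ and $(\mathcal C^*)'=1$. Solving it upwards continues $\mathcal C$ to $\operatorname{Im}w<1/2$, with the same bounds and smooth dependence on $c$. Reflection in the bottom and Cauchy's estimates finish the proof. □

Let $H(c)=\frac12\iint|\nabla\Phi_c|^2dz\,dx+\frac12\int h_c^2dx$ be the energy per unit length of crest. Write $H_0=H(c_0)$ and $H_0'=H'(c_0)$. The depth-integrated energy flux of the wave is $c\int(\partial_x\Phi_c)^2dz$, and for a travelling wave it equals $c$ times the energy density. Hence

$$H(c)=\iint(\partial_x\Phi_c)^2\,dz\,dx.\tag{7}$$

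## 3.2 Linear stability

Let $H^s_a=e^{-a\xi}H^s$, and let $|\cdot|_s$ be the norm of $\mathcal X^s=H^s_a(\mathbb R^2)\times H^{s+1/2}_a(\mathbb R^2)$.

Suppose $g$ vanishes on the top of a layer of depth at most $5/4$, and $|\nabla\sigma|\le8a\sigma$. Poincaré's inequality in $z$ gives

$$\int\nabla g\cdot\nabla(\sigma^2g)=\|\nabla(\sigma g)\|^2-\|g\nabla\sigma\|^2\ge\tfrac14\|\sigma g\|_{H^1}^2 .\tag{8}$$

Hence, in $\Omega_0=\{-1<z<h^0(\xi)\}$, the problem $\Delta\Psi=f$ with $\Psi=\chi$ on the top and $\Psi_z=0$ on the bottom is uniquely solvable in $H^1_a$. We write $\nabla\Psi\cdot n=G\chi+Kf$. By elliptic regularity, $K:L^2_a\to H_a^{1/2}$ and $G:H^s_a\to H_a^{s-1}$ are bounded for $\frac12\le s\le\frac32$.

The linearization of (1), in terms of the elevation and the trace of the perturbation potential, is

$$L\begin{pmatrix}\zeta\\ \chi\end{pmatrix}=\begin{pmatrix}\partial_\xi(\mathfrak d\zeta)+G\chi\\ \mathfrak d\,\chi_\xi-\mathfrak a\zeta\end{pmatrix}.\tag{9}$$

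Here $\mathfrak d=c_0-\Phi^0_\xi$ and $\mathfrak a=-P^0_z$ are evaluated on the surface, and $P^0$ is the pressure of the wave. Up to scaling time and potential by $c_0$, this is the operator of [PS16, RS24].

Fourier transformation in $y$ gives operators $L(\kappa)$ on $L_a^2(\mathbb R)\times H_a^{1/2}(\mathbb R)$. The vectors
$$Z_1=(h^0_\xi,\Phi^0_\xi|_{z=h^0}),\qquad Z_2=(\partial_ch^0,\partial_c\Phi^0|_{z=h^0})$$
satisfy $L(0)Z_1=0$ and $L(0)Z_2=-Z_1$. We use the following known results.

**Theorem 3.2** *Let $\varepsilon$ be sufficiently small.*

**a)** [PS16, Theorem 3.1] *$L(0)$ generates a $C^0$ semigroup. Zero is an isolated eigenvalue, with spectral projection $Z_1\pi_1+Z_2\pi_2$, and the semigroup decays exponentially on the kernel of this projection. The functionals $\pi_1,\pi_2$ span the same space as*
$$\int(\zeta\,\Phi^0_\xi-\chi h^0_\xi)\,d\xi\quad\text{and}\quad\int\big(\zeta\,[\partial_c\Phi^0-\partial_c\Phi^0(-\infty)]-\chi\,\partial_ch^0\big)d\xi .$$

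**b)** [RS24, Theorems 1.2 and 1.4, Corollary 1.5, section 2] *$L$ generates a $C^0$ semigroup on $\mathcal X^0$. For some $\kappa_1>0$, the double eigenvalue continues smoothly to eigenvalues $\lambda(\pm\kappa)$ of $L(\kappa)$ for $|\kappa|\le\kappa_1$, with*

$$\lambda(\kappa)=i\lambda_1\kappa-\lambda_2\kappa^2+O(\kappa^3),\qquad\lambda_1,\lambda_2>0,\tag{10}$$

*and $\operatorname{Re}\lambda(\kappa)<0$ for $\kappa\ne0$. The semigroup decays exponentially on the spectral subspace complementary to these modes.*

The sign of $\operatorname{Re}\lambda$ comes from (10). The expansion is constructed in the variables $\kappa/\varepsilon^2$ and $\lambda/\varepsilon^3$, uniformly in $\varepsilon$, and $\kappa_1$ is a small multiple of $\varepsilon^2$.

Moving $\kappa^2\Psi$ to the right side of the elliptic problem shows that $L(\kappa)=L(0)+\kappa^2L_1+O(\kappa^4)$, with bounded perturbations. Here $L_1(\zeta,\chi)=(K(0)\Psi_\chi,0)$, where $\Psi_\chi$ is the planar harmonic extension of $\chi$. Set $d_j=-\pi_jL_1Z_j$.

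**Lemma 3.3** *We have $H_0'>0$, $d_1+d_2=2\lambda_2$, and*

$$H_0'\,\pi_2(\zeta,\chi)=c_0\int(\zeta\,\Phi^0_\xi-\chi h_\xi^0)\,d\xi,\qquad H_0'd_2=-c_0\iint\Phi^0_\xi\,\partial_c\Phi^0\,dz\,d\xi.\tag{11}$$

**Proof.** The functional on the right of the first identity is nonzero and vanishes on $Z_1$, so it is a nonzero multiple of $\pi_2$. On the surface, $\nabla\Phi^0\cdot n=-c_0h^0_\xi$ and $\frac12|\nabla\Phi^0|^2+h^0=c_0\Phi^0_\xi$. Differentiating $H$ therefore shows that the value of this functional on $Z_2$ is $H_0'$. This proves the first identity and $H_0'\neq0$.

Green's formula now gives the second identity, and also $H_0'\,\pi_2L_1Z_1=c_0\iint(\Phi_\xi^0)^2>0$.

On its two-dimensional spectral subspace, in the coordinates $\pi_1,\pi_2$, the operator $L(\kappa)$ has the matrix
$$\begin{pmatrix}0&-1\\0&0\end{pmatrix}+\kappa^2(\pi_iL_1Z_j)_{ij}+O(\kappa^4).$$
Comparing its trace and determinant with (10) gives $d_1+d_2=2\lambda_2$ and $\pi_2L_1Z_1=\lambda_1^2$. Hence $H_0'>0$. □

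For $\kappa_0\in(0,1]$, let $\Pi$ be the Fourier projection onto $|\kappa|\le\kappa_0$.

**Lemma 3.4** *Let $Y\in C^1([0,t],\mathcal X^0)\cap C([0,t],\mathcal X^1)$. If $\Pi Y=0$ and $Y_t=LY+F$, then*

$$\int_0^t|Y|_{-3}^2\le C(\kappa_0)\Big(|Y(0)|_0^2+\int_0^t|F|_{-1}^2\Big).\tag{12}$$

*If instead $\Pi Y=Y$, $\pi_1Y=\pi_2Y=0$ and $Y_t=L(0)Y+F$, then (12) holds with a constant independent of $\kappa_0$.*

**Proof.** In the first case, $e^{tL}(1-\Pi)$ decays exponentially by Theorem 3.2 b), since $\operatorname{Re}\lambda$ has a negative maximum on $\kappa_0\le|\kappa|\le\kappa_1$.

Let $L_d$ and $L_o$ be the diagonal and off-diagonal parts of (9), and let $N=\langle D_y\rangle^{-1}$. Then $NL_d^{-1}$ maps $\mathcal X^{s-1}$ to $\mathcal X^s$, and $L_o$ maps $\mathcal X^s$ to $\mathcal X^{s-1/2}$ for $0\le s\le1$. Applying the identity
$$NF=L(NL_d^{-1}F)-L_oNL_d^{-1}F$$
twice gives $N^2F=F_0+LF_1$ with $|F_0|_0+|F_1|_0\le C|F|_{-1}$.

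Fix $\nu$ large. The function $\tilde Y=(\nu-L)^{-1}N^2Y$ then solves the same equation as $Y$, with a source bounded in $\mathcal X^0$ by $C|F|_{-1}$. Also $|Y|_{-3}\le C|\tilde Y|_0$. Duhamel's formula and Young's inequality give (12).

The second case is identical, using Theorem 3.2 a) with $y$ as a parameter. □

# 4 Energy estimates near a modulated wave

## 4.1 The idea

We compare the solution with (2) by means of a relative energy. The field $U$ is deliberately not a gradient. The potential jumps across the wave by an amount depending on $c$, so $\nabla\Phi$ has a transverse component that does not decay behind the wave and carries infinite energy. In contrast, $U$ is localized in $\xi$, and so are all the errors it produces.

We use three parameters $\kappa_0$, $R$, $\mu$, to be chosen in this order, with $e^{-aR}\le\kappa_0$ and $\mu\le\kappa_0^2$. In sections 4 and 5, the constants $C,\gamma>0$ and those implied by $O(\cdot)$ are independent of these parameters. Constants $C_*$ may depend on $\kappa_0$ and $R$. No constant depends on $M$, $T$ or $\delta$.

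Define
$$\theta=\frac1{1+e^{3a(\xi-R)}},\qquad\rho=e^{a\xi}\theta,\qquad\omega=e^{aR}\operatorname{sech}(2a(\xi-R)).$$
Then

$$e^{a\xi}|\theta'|\le C\omega\le C\rho,\quad\omega\le2e^{-aR}e^{2a\xi},\quad\rho\ge\tfrac12e^{-2a|\xi|},\quad\|\rho\|_{L^2(d\xi)}\le Ce^{aR}.\tag{13}$$

The functions $X-c_0t$ and $c-c_0$ will be $C^1$ in time with values in $\Pi L^2(\mathbb R)$. Put
$$\alpha=X_t-c\langle k\rangle,\qquad\Lambda=|\alpha|+|(c_t,k_t)|+|(c_y,k_y)|+|(c_{yy},k_{yy})|,$$
$$\mathcal D=\|V\|_\rho+\|\Lambda\|,\qquad\mathcal A=\|V\|_\omega+e^{-aR}\|\Lambda\|,\qquad\mathcal N=\|(c_y,k_y)\| .$$
Our goal is to bound $\mathcal D$ in $L^2(dt)$. The quantity $\mathcal A\le C\mathcal D$ measures what arrives from far ahead of the wave. Until section 5.3, where it is justified, we assume

$$\|\zeta\|_{C_b^2}+\|v\|_{C_b^1}+\|(c-c_0,k,X_t-c_0,c_t)\|+\mathcal D\le\mu.\tag{14}$$

By Bernstein's inequality, $c-c_0$, $k$, $X_t-c_0$, $c_t$ and their $y$-derivatives are then $O(\mu)$ pointwise, and so is $\Lambda$.

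## 4.2 The relative energy

Let $B=c\langle k\rangle\Phi_\xi$, $P=B-\frac12|U|^2-z$ and $q=p-P$. If $c,k$ are constant and $\alpha=0$, then $(h,U,P)$ is a rotated solitary wave and solves (1). In general we still have $P=0$ at $z=h$, and $U_3=0$, $P_z=-1$ at $z=-1$. The chain rule and Lemma 3.1 give

$$\begin{gathered}|U_t+U\cdot\nabla U+\nabla(P+z)|+|\operatorname{div}U|+|\nabla\operatorname{div}U|+|\Delta P+\partial_iU_j\partial_jU_i|\le C\ell^2\Lambda,\\ |P_t+U\cdot\nabla P|\le C\ell^2(|z-h|+\Lambda),\qquad|P_z+1|\le\min(\tfrac12,C\ell^2).\end{gathered}\tag{15}$$

Writing $u_\parallel=(u_1,u_2)$, define
$$E=\int_{-1}^\eta\tfrac12|v|^2dz-\int_h^\eta P\,dz,\qquad J=\int_{-1}^\eta\big(\tfrac12|v|^2u_\parallel+qv_\parallel\big)dz-\int_h^\eta PU_\parallel\,dz .$$
The density $E$ is comparable to $\zeta^2+\int|v|^2dz$. Moreover
$$2E=(1+O(\ell^2))\zeta^2+\int|v|^2dz,\qquad J=\int qv_\parallel\,dz+O\big((\mu+\ell^2)E\big).$$

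**Lemma 4.1** *We have*

$$E_t+\nabla\cdot J=\Sigma,\qquad|\Sigma|\le C\ell^2\Big(E+\Lambda^2+\Lambda\int|q|\,dz\Big)=:C\,\Xi.\tag{16}$$

**Proof.** Let $f=U_t+U\cdot\nabla U+\nabla(P+z)$. Then $v_t+u\cdot\nabla v+\nabla q=-v\cdot\nabla U-f$. Multiply by $v$ and integrate in $z$. Since $q=-P$ on $\Gamma$,
$$\partial_t\!\int\tfrac12|v|^2+\nabla\cdot\!\int\big(\tfrac12|v|^2u_\parallel+qv_\parallel\big)=(Pv\cdot n)|_\Gamma-\int\big(v\cdot(v\cdot\nabla U+f)+q\operatorname{div}U\big).$$
Since $P=0$ at $z=h$ and $\eta_t-U\cdot n=v\cdot n$, we also have
$$\partial_t\!\int_h^\eta P+\nabla\cdot\!\int_h^\eta PU_\parallel=(Pv\cdot n)|_\Gamma+\int_h^\eta(P_t+U\cdot\nabla P+P\operatorname{div}U).$$
Subtract the two identities and use (15). □

## 4.3 The pressure

Call a smooth, bounded, positive weight $\sigma(x,y)$ *admissible with rate* $\beta\le8a$ if $|\nabla\sigma|\le\beta\sigma$ and $\Delta\log\sigma\le|k_y|$. By log-concavity, $\rho$ and $\omega$ are admissible with rate $3a$, and $\omega\ell$ with rate $8a$. Let
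$$r=\tfrac12\big((1+\eta)^2-(1+z)^2\big),$$
which is comparable to $\eta-z$.

**Lemma 4.2** *If $\sigma$ is admissible with rate $\beta$, then*

$$\|\sigma r^{-1/4}q\|\le C\big(\|V\|_\sigma+\|\sigma\ell\Lambda\|\big).\tag{17}$$

*If $\sigma\ell$ is admissible as well, then*

$$\|\sigma q\|\le(1-2\beta^2)^{-1/2}\|\sigma\zeta\|+C\big(\sqrt\mu\,\|V\|_\sigma+\|V\|_{\sigma\ell}+\|\sigma\ell\Lambda\|\big).\tag{18}$$

**Proof.** From $-\Delta p=\partial_iu_j\partial_ju_i$ and (15),
$$-\Delta q=\operatorname{div}\big(v\cdot\nabla(u+U)\big)+O(\ell^2\Lambda).$$
On the bottom, both $q_z$ and the third component of $v\cdot\nabla(u+U)$ vanish. Write $q=q_1+q_2$ in $H^1$, where $q_1$ is harmonic, equals $-P$ on $\Gamma$, and satisfies the Neumann condition on the bottom. Then (8) gives
$$\|\sigma q_2\|_{H^1}\le C\|\sigma(\mu+\ell^2)v\|+C\|\sigma\ell^2\Lambda\| .$$

The function $\sigma^2r$ vanishes on $\Gamma$, and its $z$-derivative vanishes on the bottom. Let $\tau=|\eta|+|\nabla\eta|+|\nabla^2\eta|+|k_y|$. Then
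$$-\Delta(\sigma^2r)\ge\sigma^2(1-2\beta^2-C_0\tau),\qquad-\nabla(\sigma^2r)\cdot n\le\sigma^2(1+C_0\tau)\ \text{ on }\Gamma.$$
For any $g$ with $\sigma g\in H^1$ and $g_z=0$ on the bottom, Green's formula for $g^2$ and $\sigma^2r$ yields

$$\int_\Omega\sigma^2\big[(1-2\beta^2-C_0\tau)g^2+2r|\nabla g|^2\big]\le\int_{\mathbb R^2}\sigma^2(1+C_0\tau)g^2|_\Gamma-2\int_\Omega\sigma^2rg\,\Delta g.\tag{19}$$

Since $\tau\le C_0\varepsilon^2+C\mu$ is small, we obtain $\|\sigma q_1\|+\|\sigma r^{1/2}\nabla q_1\|\le C\|\sigma\zeta\|$. An integration by parts in $z$ shows that
$$\|\sigma r^{-1/4}g\|\le C\big(\|\sigma g\|+\|\sigma r^{1/2}g_z\|\big),$$
and (17) follows.

For (18), apply (19) to $q_1$ again. This time use $\tau\le C(\mu+\ell^2)$, the relation $-P|_\Gamma=(1+O(\ell^2))\zeta$, and the bound $\|\sigma\ell q_1\|\le C\|\sigma\ell\zeta\|$ just proved. □

In particular, $\|\rho r^{-1/4}q\|\le C\mathcal D$ and $\|\omega q\|\le C\mathcal A$. Together with (13), this gives

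$$\int e^{4a|\xi|}\,\Xi\,dx\,dy\le C\mathcal D^2.\tag{20}$$

## 4.4 Monotonicity

The next lemma expresses that, away from the wave, energy travels with speed at most about one.

**Lemma 4.3** *Let $\sigma=\operatorname{sech}(\beta_0(x-Y))$ and $w=\int_{-\infty}^x\sigma^2dx$, where either*

*i) $Y=X+R$ and $\beta_0=2a$, or*

*ii) $Y=x_0+c_2t$ with $c_2>1$, $0<\beta_0\le2a$ and $2\beta_0^2<1-c_2^{-2}$.*

*Then, for small $\mu$,*

$$\frac d{dt}\int wE+\gamma\|V\|_\sigma^2\le C\int w\,\Xi.\tag{21}$$

*In case ii), the constants and the threshold for $\mu$ depend on $c_2$ and $\beta_0$, but not on $x_0$.*

**Proof.** By (16), the derivative equals $\int\sigma^2(J_1-Y_yJ_2-Y_tE)+\int w\Sigma$. The first integral is at most
$$-\tfrac12(\inf Y_t)\|V\|_\sigma^2+(1+C\mu)\|\sigma q\|\|\sigma v\|+C\mu\|V\|_\sigma^2+C\|V\|_{\sigma\ell}^2 .$$
In both cases $\sigma$ has a rate $\beta$ for which $\inf Y_t$ exceeds $(1-2\beta^2)^{-1/2}$ by a fixed amount. In case i) this holds with $\beta=3a$, because $18a^2<\varepsilon^2=1-c_0^{-2}$. Now use (18), Young's inequality and $\sigma^2\le2\beta_0w$. □

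In case i) we have $e^{2aR}w\le Ce^{-2aR}e^{4a\xi}$. We integrate (21) in time, integrate (16) in space and time, and use (20). If $\|V(0)\|_1\le\delta$, the result is

$$\int_0^t\mathcal A^2\le C_*\delta^2+Ce^{-2aR}\int_0^t\mathcal D^2,\qquad\|V(t)\|_1^2\le C\delta^2+C\int_0^t\mathcal D^2.\tag{22}$$

# 5 The nonlinear stability proof

## 5.1 The idea

The perturbation need not belong to a weighted space, so we cut it off near $\xi=R$. The resulting variable $W$ satisfies the linearized equation with an error $O(\mu\mathcal D+\mathcal A)$, which is small by (22). The error is controlled only in a weak norm, but a damping estimate shows that a weak norm of $W$ suffices to bound $\mathcal D$. Lemma 3.4 then reduces everything to the quantity $\mathcal N$, which describes the crest.

To bound $\mathcal N$, we subtract (16) from the exact energy balance. This puts the equations for the crest into conservation form, up to a source that is integrable in $t$ and $y$. They have a convex entropy, which removes the dangerous quadratic terms.

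## 5.2 The weighted variable

Write $u=\nabla\phi$ with $\phi_t+\frac12|u|^2+p+z=0$. Set $\varphi=\phi-\Phi$ and $\Phi^\sharp=c_y\partial_c\Phi+k_y\partial_k\Phi$. Then

$$\begin{gathered}v=\nabla\varphi+(0,\Phi^\sharp,0),\\ \varphi_t+U\cdot v+\tfrac12|v|^2+q=\alpha\Phi_\xi-c_t\partial_c\Phi-k_t\partial_k\Phi.\end{gathered}\tag{23}$$

All derivatives of $\Phi$ in $(\xi,z,c,k)$ are $O(\ell_+)$, where $\ell_+=\min(1,e^{-8a\xi})$. Since $h$ and $\Phi$ are even in $k$, both $\partial_kh$ and $\partial_k\Phi$ are $O(\mu\ell_+)$.

The energy controls only the gradient of $\varphi$, so we subtract a local mean. Fix $m\in C_c^\infty((-1,1)\times(-1,-\frac12))$ with integral one, and define
$$\bar\varphi(t,y)=\iint m(\xi-R,z)\,\varphi\,dz\,d\xi,\qquad\psi=\varphi-\bar\varphi,\qquad W=\theta\,(\zeta,\psi|_\Gamma).$$
We regard $W$ as a function of $(t,\xi,y)$. For a regular solution it has the regularity required in Lemma 3.4.

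**Lemma 5.1** *We have*

$$\|\rho\psi\|_{H^1}+|W|_0\le C\mathcal D,\qquad\|\omega\psi\|_{H^1}+e^{aR}\|(\bar\varphi_t,\bar\varphi_y)\|\le C\mathcal A.\tag{24}$$

**Proof.** By (23) and (13), $\|\rho\nabla\varphi\|\le C\mathcal D$ and $\|\omega\nabla\varphi\|\le C\mathcal A$. The derivatives $\bar\varphi_t$ and $\bar\varphi_y$ are averages of $\varphi_t+X_t\varphi_x$ and $\varphi_y+k\varphi_x$ over a region where $\omega$ is comparable to $e^{aR}$. Their bounds follow from (23) and $\|\omega q\|\le C\mathcal A$.

For $\sigma=\rho$ or $\omega$, we have $\sigma(\xi)\le Ce^{-a|\xi-\xi'|}\sigma(\xi')$ whenever $\xi'$ lies between $\xi$ and $R$. At fixed $y$, apply Poincaré's inequality on the rectangle containing the support of $m(\cdot-R,\cdot)$. Then integrate $\nabla\varphi$ horizontally in the layer $z<-\frac12$, and finally vertically. Young's inequality gives $\|\sigma\psi\|\le C\|\sigma\nabla\varphi\|$. The bound on $W$ follows from the trace theorem. □

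**Lemma 5.2** *If $\|V(0)\|_1\le\delta$, then*

$$\int_0^t\mathcal D^2\le C_*\delta^2+C\int_0^t\big(|W|_{-3}^2+\|\Lambda\|^2+\mathcal A^2\big).\tag{25}$$

**Proof.** Let $w(\xi)$ solve $w'=2C_1\ell^2w+\rho^2$ with $w(-\infty)=0$, where $C_1$ is the constant in (16). Then $w\le\min(C_*,Ce^{2a\xi})$ and $w'\le C\rho^2$.

We have $X_t\ge1$, while $u$ and $U$ are small. Hence (16) gives
$$\frac d{dt}\int wE\le-\frac12\int w'E+C_1\int w\ell^2E+C\int_\Omega\rho^2|q||v|+C\|\Lambda\|\mathcal D .$$
The first two terms on the right add up to $-\frac12\int\rho^2E$. By (17),
$$\int_\Omega\rho^2|q||v|\le C\mathcal D\,\|\rho r^{1/4}v\|\le C\mathcal D^{3/2}\|\rho r^{1/2}v\|^{1/2}.$$

Apply (19) to $g=\psi$, for which $\Delta\psi=-\Delta\Phi-\bar\varphi_{yy}$, and integrate the term containing $\bar\varphi_{yy}$ by parts. We have $\|\rho\Delta\Phi\|\le C\|\Lambda\|$. Using (23), (24) and interpolation, we find
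$$\begin{aligned}\|\rho r^{1/2}v\|^2&\le C\|\rho\psi|_\Gamma\|^2+C\mathcal D(\|\Lambda\|+\mathcal A)\\&\le C\mathcal D^{5/3}|W|_{-3}^{1/3}+C\mathcal D(\|\Lambda\|+\mathcal A).\end{aligned}$$
Young's inequality and integration in time give (25). □

**Lemma 5.3** *With $f=k_y\Phi^0_\xi-c_{yy}\partial_c\Phi^0$, we have*

$$W_t=LW+\alpha Z_1-c_tZ_2+(Kf,0)+F,\qquad|F|_{-1}\le C(\mu\mathcal D+\mathcal A).\tag{26}$$

**Proof. a) Equations on the surface.** Subtract the kinematic condition of the rotated wave from $\eta_t=u\cdot n$. Also compute $\varphi_t+u\cdot\nabla\varphi$ on $\Gamma$ from (23). In the laboratory frame this gives

$$\zeta_t+\nabla\cdot\int_h^\eta U_\parallel\,dz=\nabla\varphi\cdot n+\alpha h_\xi-c_t\partial_ch+O(\mu\Lambda\ell_+),\tag{27}$$

$$(\partial_t+u_\parallel\cdot\nabla)(\varphi|_\Gamma)=\big(P+\tfrac12|v|^2+\alpha\Phi_\xi-c_t\partial_c\Phi\big)\big|_\Gamma+O(\mu\Lambda\ell_+).\tag{28}$$

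The remainders consist of $k_t\partial_kh$, $U_2(c_y\partial_ch+k_y\partial_kh)$, $\int_h^\eta\operatorname{div}U$, $\eta_y\Phi^\sharp$, $k_t\partial_k\Phi$ and $u_2\Phi^\sharp$. We pass to the variables $(\xi,y)$ and multiply by $\theta$.

**b) The local terms.** We have $P|_\Gamma=-\mathfrak a\zeta+O(\mu\zeta)$ and $\int_h^\eta U_\parallel\,dz=(c_0-\mathfrak d,0)\zeta+O(\mu\zeta)$. The coefficients $X_t$, $k$ and $u_\parallel|_\Gamma$ differ from their unperturbed values by $O(\mu)$ in $C^1_b$, and such functions are multipliers on $H^{-1}$ and $H^{-1/2}$. By (24), replacing all coefficients by their unperturbed values therefore costs $O(\mu\mathcal D)$ in $\mathcal X^{-1}$.

Commuting $\theta$ with $\partial_\xi$ costs $O(\mathcal A)$, by (13) and (24). So does dropping the terms with $\bar\varphi_t$ and $\bar\varphi_y$. Replacing $\theta Z_j$ by $Z_j$ costs $O(e^{-3aR}\|\Lambda\|)$.

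For the term $|v|^2$, note that $\|\rho v|_\Gamma\|_{H^{-1/2}}\le C\mathcal D$. Indeed, the tangential components are derivatives of $\psi|_\Gamma$, up to $\bar\varphi_y+\Phi^\sharp$. The normal component is controlled by $\|\rho v\|+\|\rho\operatorname{div}v\|$. Since $\|v\|_{C^1_b}\le\mu$, this term also contributes $O(\mu\mathcal D)$.

**c) The normal derivative.** For a test function $g$, Green's formula gives
$$\int\theta(\nabla\varphi\cdot n)\,g|_\Gamma=\int_\Omega\Big(\nabla(\theta\psi)\cdot\nabla g+(\theta\nabla\bar\varphi-\psi\nabla\theta)\cdot\nabla g+(\nabla\theta\cdot\nabla\varphi-\theta\Delta\Phi)g\Big).$$
By the chain rule, $-\Delta\Phi=f+O(\mu\Lambda\ell_+)$. Map $\Omega$ onto $\Omega_0$ by $x\mapsto\xi$ and a linear stretching of $z+1$. The differential of this map is $I+O(\mu)$. If $\Psi$ denotes the transported function $\theta\psi$, then by (24) the right side becomes
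$$\int_{\Omega_0}(\nabla\Psi\cdot\nabla g+fg)+O(\mu\mathcal D+\mathcal A)\,\|e^{-a\xi}g\|_{H^1}.$$

Let $\Psi^*$ solve $\Delta\Psi^*=f$, with the same trace $W_2$ on the top and the Neumann condition on the bottom. Taking $g=e^{2a\xi}(\Psi-\Psi^*)$ and using (8), we get $\|\Psi-\Psi^*\|_{H^1_a}\le C(\mu\mathcal D+\mathcal A)$. Taking $g$ arbitrary then shows that
$$\theta\,\nabla\varphi\cdot n=GW_2+Kf+O(\mu\mathcal D+\mathcal A)\quad\text{in }H_a^{-1/2}.$$
This completes the proof. □

## 5.3 The modulation parameters

We start from $X(0)=0$ and $c(0)=c_0$, and impose

$$\Pi\pi_jW(t)=e^{-t}\,\Pi\pi_jW(0),\qquad j=1,2.\tag{29}$$

Let $\mathcal S=\|V\|_1+\|(c-c_0,k)\|$, so that $\mathcal S(0)\le\delta$.

**Lemma 5.4** *Let $R$ be large, let $\mu$ be small depending on $R$, and let $K_1\ge2$. If $\delta_0$ is small depending on $\kappa_0,R,\mu,K_1$, then (29) determines $C^1$ functions $X-c_0t$ and $c-c_0$ with values in $\Pi L^2$, for as long as $t<T$ and $\mathcal S\le K_1\delta$. On this interval (14) holds, and*
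$$\|(X_t-c_0,c_t)\|+\mathcal D\le C_*(\mathcal S+\delta).$$

**Proof.** Suppose $\mathcal S\le K_1\delta$. By (4) and interpolation,
$$\|\zeta\|_{C^2_b}\le C\mathcal S^{1/4}M^{3/4},\qquad\|v\|_{C_b^1}\le C\mathcal S^{2/7}M^{5/7}.$$
The first bound ensures that $\eta<1/4$ and that $\Omega$ is uniformly Lipschitz, as the second requires. Both are at most $C(K_1\delta_0)^{1/4}$.

Under a variation $(\dot X,\dot c)$ at fixed $(t,\xi,y)$, the function $\zeta$ changes by $\dot X\eta_x-\dot c\,\partial_ch-\dot X_y\partial_kh$. The function $\varphi|_\Gamma$ changes by $\dot X(u_1+v_3\eta_x)-\dot c\,\partial_c\Phi-\dot X_y\partial_k\Phi$. The change of $\bar\varphi$ is $O(\mu+e^{-8aR})\|(\dot X,\dot c)\|$ in $L^2$. Hence $W$ changes by $\dot XZ_1-\dot cZ_2$, up to an error of size $(C_*\mu+Ce^{-aR})\|(\dot X,\dot c)\|$ in $L^2_a\times L^2_a$. The Jacobian of (29) is thus uniformly invertible on $(\Pi L^2)^2$, and the implicit function theorem applies.

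To bound the partial time derivative of (29), freeze $X-c_0t$ and $c$. For these frozen parameters $\mathcal D\le C_*\mathcal S$, so (14) holds at the time considered. Then (24) and (26) give $|W|_0+|W_t|_{-1}\le C_*\mathcal S$. Inverting the Jacobian yields the stated bound for the actual parameters, and with it (14). Since the time derivatives are bounded, the solution of (29) can be continued. □

From now on we work on this interval. We put
$$\mathcal R=\kappa_0\mathcal D+\mathcal A+e^{-t}\mathcal D(0),$$
and write $O(\mathcal R)$ for terms whose $L^2$ norm, or $\mathcal X^{-1}$ norm, is at most $C\mathcal R$. Note that $\mathcal D(0)\le C_*\delta$ and $\mathcal R\le C\mu$.

Let $g$ be smooth with $g(c_0,0)=0$. The linear part of $g(c,k)$ is band-limited, and the rest has $y$-derivative $O(\mu\mathcal N)$. Therefore

$$\|(1-\Pi)g(c,k)\|\le C\kappa_0^{-1}\mu\,\mathcal N\le C\mathcal R.\tag{30}$$

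This applies in particular to $(1-\Pi)\alpha=-(1-\Pi)(c\langle k\rangle-c_0)$.

For the low frequencies, (26) and the expansion of $L(\kappa)$ give
$$\partial_t\Pi W=L(0)\Pi W+(\Pi\alpha)Z_1-c_tZ_2+k_yL_1Z_1+O(\mathcal R).$$
Apply $\pi_1$ and $\pi_2$, and use (29) together with $k_t=\Pi\partial_y(\alpha+c\langle k\rangle)$. We obtain

$$\alpha=d_1k_y+O(\mathcal R),\qquad c_t=\lambda_1^2k_y+O(\mathcal R),\qquad\|\Lambda\|\le C(\mathcal N+\mathcal R).\tag{31}$$

Now apply Lemma 3.4 to $(1-Z_1\pi_1-Z_2\pi_2)\Pi W$ and to $(1-\Pi)W$. The source in the equation for the latter is $(1-\Pi)(\alpha Z_1+F)$. This gives

$$\int_0^t|W|_{-3}^2\le C_*\delta^2+C\int_0^t(\mathcal N^2+\mathcal R^2)+C(\kappa_0)\int_0^t(\mathcal A^2+\mu^2\mathcal D^2).\tag{32}$$

## 5.4 Diffusion along the crest

The equation for $c_t$ in (31) is too crude for an energy estimate, because its error is neither a derivative nor integrable in time. We replace it by a balance law.

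The total energy density $\int\frac12|u|^2dz+\frac12\eta^2$ is conserved, with flux $\int(\frac12|u|^2+p+z)u_\parallel\,dz$. Subtract (16) from this conservation law. Every remaining term contains a factor that decays exponentially in $\xi$, so we may integrate in $x$. By (20),

$$\mathcal E_t+\mathcal F_y=Q,\qquad\|Q\|_{L^1}\le C\mathcal D^2,\tag{33}$$

where
$$\mathcal E=\langle k\rangle H(c)+\int\Big(\int_h^\eta B\,dz+\int_{-1}^\eta U\cdot v\,dz\Big)d\xi,$$
$$\mathcal F=\int\Big(\int_{-1}^\eta\big[(B+U\cdot v)u_2+qU_2\big]dz+\int_h^\eta PU_2\,dz\Big)d\xi .$$
We set $b=\Pi(\mathcal E-H_0)$.

**Lemma 5.5** *We have*

$$\begin{gathered}b=\langle k\rangle H(c)-H_0+O(\mathcal R),\qquad b_y=H_0'c_y+O(\mathcal R),\\ \Pi\mathcal F=-ckH(c)-d_2b_y+O(\mathcal R).\end{gathered}\tag{34}$$

**Proof.** Up to $O(\mu\mathcal D)$, the integral in $\mathcal E$ equals
$$\int c_0\Phi^0_\xi\zeta\,d\xi+\iint(\Phi^0_\xi\psi_\xi+\Phi_z^0\psi_z)\,dz\,d\xi .$$
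Integrate by parts at fixed $y$, using $\Phi_z^0-\eta_x\Phi^0_\xi=-c_0h^0_\xi+O(\mu\ell^2)$ on $\Gamma$. By (11), the result is $H_0'\pi_2(\zeta,\psi|_\Gamma)+O(\mu\mathcal D)$. Inserting the cut-off $\theta$ costs $O(e^{-3aR}\mathcal D)$. By (29), it follows that
$$b=\Pi\big(\langle k\rangle H(c)-H_0\big)+O(\mathcal R),$$
with a band-limited remainder. Together with (30), this proves the first two relations.

In $\mathcal F$, the identity (7) gives $\iint_{z<h}BU_2=-ckH(c)$. We have $U_2=O(\mu\ell^2)$, $u_2=O(\mu)$ and $\|\rho q\|\le C\mathcal D$. Hence
$$\mathcal F=-ckH(c)+c_0\iint_{z<\eta}\Phi^0_\xi v_2+O(\mu\mathcal D).$$
With $\tilde\partial_y$ denoting the derivative at fixed $\xi$, (23) gives
$$v_2=\tilde\partial_y\psi-k\psi_\xi+\bar\varphi_y+\Phi^\sharp .$$
The first term contributes $c_0\partial_y\iint\Phi^0_\xi\psi+O(\mu\mathcal D)$, whose projection by $\Pi$ is $O(\kappa_0\mathcal D)$. The next two contribute $O(\mu\mathcal D+\mathcal A)$. By (11), the last contributes $-d_2H_0'c_y+O(\mu\mathcal D)$. Now use (30) once more. □

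**Proposition 5.6** *If $\kappa_0$ is sufficiently small, then*

$$\|(k,b)(t)\|^2+\int_0^t\mathcal N^2\le C\delta^2+C\int_0^t\mathcal R^2.\tag{35}$$

**Proof.** By (34), $b=O(\mu)$ in $L^2$, and hence in $L^\infty$. Since $H_0'>0$, the relation $\langle k\rangle H(\hat c)=H_0+b$ defines a smooth function $\hat c(k,b)$. By (34), $\hat c=c+O(\mathcal R)$. Equations (31), (33) and (34) become

$$\begin{aligned}k_t&=\partial_y\big(\hat c\langle k\rangle+d_1k_y+O(\mathcal R)\big),\\ b_t&=\partial_y\big(\hat ckH(\hat c)+d_2b_y+O(\mathcal R)\big)+\Pi Q,\end{aligned}\tag{36}$$

with $\|\Pi Q\|\le C\mathcal D^2$. Define
$$S(k,b)=b-c_0\int_{c_0}^{\hat c}\frac{H'(s)}s\,ds .$$
Then
$$S_k=\frac{c_0kH(\hat c)}{\hat c\langle k\rangle^2},\qquad S_b=1-\frac{c_0}{\hat c\langle k\rangle}.$$
Thus $S$ and its gradient vanish at the origin, where its Hessian is $\operatorname{diag}(H_0,1/(c_0H_0'))$. Moreover
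$$S_k\,\partial_y(\hat c\langle k\rangle)+S_b\,\partial_y(\hat ckH(\hat c))=\partial_y\Big(\hat ckH(\hat c)-\frac{c_0kH(\hat c)}{\langle k\rangle}\Big),$$
so the inviscid terms of (36) do not change $\int S\,dy$.

Put $I_1=H_0\|k_y\|^2$ and $I_2=\|b_y\|^2/(c_0H_0')$. Integrate the remaining terms by parts, and use $\|S_b\|\le C\mu$ and $\mu\mathcal D^2\le\mathcal R^2$. This gives
$$\frac d{dt}\int S=-d_1I_1-d_2I_2+O(\mathcal R\mathcal N+\mathcal R^2).$$

Lemma 3.3 gives the sign of $d_1+d_2$ only, so we add a correction. Applying $\Pi$ to (36) yields $k_t=b_y/H_0'+O(\mathcal R)$ and $b_t=c_0H_0k_y+O(\mathcal R)$. Therefore
$$\frac d{dt}\int kb_y=c_0(I_2-I_1)+O(\mathcal R\mathcal N+\mathcal R^2).$$
Since $\|b_y\|\le\kappa_0\|b\|$, the functional
$$\mathcal L=\int\Big(S+\frac{d_2-d_1}{2c_0}\,kb_y\Big)dy$$
is comparable to $\|(k,b)\|^2$. By Lemma 3.3 and (34),
$$\frac{d\mathcal L}{dt}=-\lambda_2(I_1+I_2)+O(\mathcal R\mathcal N+\mathcal R^2)\le-\gamma\mathcal N^2+C\mathcal R^2 .$$
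Finally $k(0)=0$, and $\|b(0)\|\le C\delta$ by the definition of $\mathcal E$. □

## 5.5 Conclusion

**Proof of Theorem 2.1.** Insert (31), (32) and (35) into (25), and then use the first inequality of (22). On the interval of Lemma 5.4 we obtain
$$\int_0^t\mathcal D^2\le C_*\delta^2+\Big(C\kappa_0^2+C(\kappa_0)\big(e^{-2aR}+\mu^2\big)\Big)\int_0^t\mathcal D^2 .$$
Choose $\kappa_0$ small, then $R$ large, then $\mu$ small, so that the factor in parentheses is at most $\frac12$ and all earlier requirements are met. Using (22) and (35) again, we get

$$\|V(t)\|_1^2+\|(k,b)(t)\|^2+\int_0^t\mathcal D^2\le C_*\delta^2.\tag{37}$$

It remains to bound $c-c_0$. By (31) and (34), $\|\Lambda\|\le C(\|(k,b)\|+\mathcal R)$. On the other hand,

$$\mathcal R\le2\kappa_0\|\Lambda\|+C\|V\|_\rho+C_*e^{-t}\delta.\tag{38}$$

As $\kappa_0$ is small, these bounds give $\|\Lambda\|+\mathcal R\le C_*\delta$. By (34), $\|c-c_0\|\le C_*\delta$.

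Thus $\mathcal S\le C_*\delta$, with $C_*\geq 1$ independent of $K_1$. We take $K_1=2C_*$ and then $\delta_0$ as in Lemma 5.4. By continuity, the interval of that lemma is all of $[0,T)$. The estimates (6) follow from (37), Lemma 5.4, Bernstein's inequality and $\ell\le C\rho$. □

**Proof of Theorem 2.2.** Fix $c_2\in(1,c_1)$ and $\beta_0$ as in Lemma 4.3 ii), and decrease $\mu$ and $\delta_0$ accordingly. For $t_0<t$, use that lemma with $Y(s)=c_1t-c_2(t-s)$. Since $w$ is bounded, (20) gives
$$\int_{x\ge c_1t}E(t)\le C\int w(t_0)E(t_0)+C\int_{t_0}^\infty\mathcal D^2 .$$
As $t\to\infty$ we have $Y(t_0)\to\infty$, so the first term on the right tends to zero by dominated convergence. Letting $t_0\to\infty$ proves the first assertion.

For small $\delta_0$, (6) shows that $X-c_1t\to\infty$ uniformly in $y$. Hence $\|V\|_\rho\to0$ as well. The function $\mathcal N^2$ is integrable and has a bounded derivative, so it tends to zero. By (31) and (38), $\|\Lambda\|\to0$. The inequality $\|g\|_{L^\infty}^2\le2\|g\|\|g_y\|$, applied to $c-c_0$, $k$ and $X_t-c_0$, gives the second assertion.

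Finally, $V$ is bounded in $C^1_b$ and its energy in $x\ge c_1t$ tends to zero, so it tends to zero uniformly there. The modulated wave differs from $h_{c_0}(x-X)$ and $(\nabla\Phi_{c_0})(x-X,z)$ by $O(|c-c_0|+|k|)$. This proves the last assertion. □
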